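\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\lcs}{LCS}
\DeclareMathOperator{\bx}{Box}
\DeclareMathOperator*{\avg}{avg}

\title{Approximation Schemes for Longest Common Subsequence\\ in Truly Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the Longest Common Subsequence (LCS) of two strings can be approximated in truly subquadratic time, meaning $O(n^{2-c})$ time for a constant $c>0$. Over an alphabet of size $k$, the best known ratio exceeds the trivial $1/k$ only by a small constant. Over unbounded alphabets no constant ratio is known. A recent approximation scheme [Mao and Rubinstein 2026] achieves ratio $1-\eps$, but takes $n^{2-o(1)}$ time.

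We show that for every constant $\eps>0$, a randomized algorithm finds a $1-\eps$ approximation for the LCS in truly subquadratic time, with no restriction on the alphabet or on the lengths of the strings. For binary strings, again of arbitrary lengths, we reduce the running time to $O(n^{1+\delta})$ for every constant $\delta>0$.
\end{abstract}

\section{Introduction}

Comparing two sequences is a basic step in tasks such as file differencing and genome analysis. A standard way to compare strings $A$ and $B$ is to find their \emph{longest common subsequence (LCS)}, the longest string obtainable from both by deleting symbols. Dynamic programming does this in $O(n^2)$ time for strings of length $n$, and only logarithmic factors have been saved \cite{MP80}. Under the Strong Exponential Time Hypothesis, no exact algorithm runs in truly subquadratic time \cite{ABV15,BK15}.

For the closely related edit distance problem, approximation gets around this barrier. A constant factor was first achieved in truly subquadratic time \cite{CDGKS18} and then in $O(n^{1+\delta})$ time \cite{AN20}. A recent preprint of OpenAI \cite{OAI26} estimates edit distance within any fixed factor $1+\eps$ in $n^{1+o(1)}$ expected time.

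Progress on LCS has been slower. Over an alphabet of size $k$, the best unary common subsequence is a $1/k$ approximation. Rubinstein and Song \cite{RS20} beat this ratio by a small constant for binary strings of equal length. Akmal and Vassilevska Williams \cite{AV21} did so for equal-length strings over every fixed alphabet, and He and Li \cite{HL23} removed the condition on the lengths. These algorithms can run in $O(n^{1+\delta})$ time. Over unbounded alphabets, the best ratio we know of in truly subquadratic time is $n^{-o(1)}$ \cite{Nos21}.

Two results from 2026 give ratios close to $1$, each with a limitation. Mao and Rubinstein \cite{MR26} obtain a $1-\eps$ approximation on all inputs in $n^2/2^{\log^{\Omega(1)}n}$ time, which is not truly subquadratic. The algorithm of \cite{OAI26}, combined with padding as in \cite{BDGK24}, estimates the length of the LCS up to an additive $\eps n$. This gives no multiplicative guarantee when the LCS has length $o(n)$, which can happen even for binary strings of equal length.

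\paragraph*{Our results.}
Our first result raises the ratio achievable in truly subquadratic time to $1-\eps$, on all inputs.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $c>0$ such that, given two strings of length at most $n$ over any alphabet, we can compute a $1-\eps$ approximation for their LCS with high probability in $O(n^{2-c})$ time.
\end{theorem}

Our second result shows that for binary strings, the ratio and the exponent can both be made arbitrarily close to $1$.

\begin{theorem}\label{thm:binary}
For all constants $\eps,\delta>0$, given two binary strings of length at most $n$, we can compute a $1-\eps$ approximation for their LCS with high probability in $O(n^{1+\delta})$ time. Over an alphabet of any constant size $k\ge 2$, we can compute a $(1-\eps)\cdot 2/k$ approximation within the same time bound.
\end{theorem}

Both follow from an algorithm whose running time depends polynomially on the relative length of the LCS.

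\begin{theorem}\label{thm:long}
For all $\eps,\delta>0$ there is a constant $C$ and a randomized algorithm with the following property. Given strings $A$ and $B$ of length at most $n$ over any alphabet and a number $\lambda\in(0,1]$, it returns a common subsequence in $O(n^{1+\delta}\lambda^{-C})$ time. If $\lcs(A,B)\ge\lambda n$, then with high probability this subsequence is a $1-\eps$ approximation.
\end{theorem}

Two of the ideas behind Theorem~\ref{thm:long} appear in earlier work. Mao and Rubinstein \cite{MR26} observed that an alignment is nearly straight at most scales, and that this permits sampling. The algorithm of \cite{OAI26} refines recursive estimates over many rounds. It searches widely among old estimates, reads few current ones, and chooses these by entropy-regularized online prediction \cite{RS13}. We use this framework too, though no theorem from either paper.

The main new difficulty is that when $\lambda=n^{-\Omega(1)}$, an alignment need not stay straight for more than a constant number of consecutive scales. Sampling along straight lines then has constant error and constant failure probability at each of $\Theta(\log n)$ levels. We prevent these errors from accumulating by a second recursion, on the number of rounds (Lemma~\ref{lem:rounds}).

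Section~\ref{sec:reduction} derives Theorems~\ref{thm:main} and~\ref{thm:binary} from Theorem~\ref{thm:long}. Section~\ref{sec:long} proves Theorem~\ref{thm:long}, with one lemma deferred to Section~\ref{sec:rounds}.

\paragraph*{Preliminaries.}
We write $\lcs(A,B)$ for the length of the LCS. An $\alpha$ approximation is a common subsequence of length at least $\alpha\cdot\lcs(A,B)$; our algorithms output the subsequence itself. We work on a word RAM in which each symbol fits in one word. We write $\log$ for the base $2$ logarithm and $a^+$ for $\max(a,0)$.

\section{Reduction to Long Subsequences \& Input Length Conditions}
\label{sec:reduction}

A short LCS can be found exactly in truly subquadratic time, so Theorem~\ref{thm:main} follows quickly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C$ from Theorem~\ref{thm:long} with $\delta=1/2$. Set $c'=1/(2C+2)$ and $\lambda=n^{-c'}$, so that the algorithm of that theorem takes $O(n^{2-c'})$ time.

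We also run a classical dynamic program (cf.~\cite{Hir77}). For each $i\le n$ and $j\le\lceil\lambda n\rceil$, it finds the shortest prefix of $B$ sharing a subsequence of length $j$ with the first $i$ symbols of $A$. Entry $(i,j)$ is obtained from entries $(i-1,j)$ and $(i-1,j-1)$ by a binary search among the occurrences in $B$ of the $i$th symbol of $A$. This takes $O(n^{2-c'}\log n)$ time and finds an exact LCS if $\lcs(A,B)\le\lambda n$. Returning the longer of the two outputs proves the theorem for any $c<c'$.
\end{proof}

For binary strings we can instead shrink both inputs until they are not much longer than their LCS.

\begin{lemma}[Binary Sparsification]\label{lem:kernel}
For every $\eps>0$ there is a constant $a$ for which the following holds. Given a binary string $Y$ of length at most $n$ and an integer $1\le m\le n$, we can find in $O(n\log^a n)$ time a subsequence $Y'$ of $Y$ of length $O(m\log^a n)$ such that
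\[\lcs(Z,Y')\ge(1-\eps)|Z|\]
for every subsequence $Z$ of $Y$ with $|Z|\le m$.
\end{lemma}

\begin{proof}
Let $K=\lceil4/\eps\rceil$. We view $Z$ as a set of positions of $Y$. We first find a set $P$ of $O(Km)$ positions such that every $Z$ with $|Z|\le m$ satisfies one of the following:
\begin{enumerate}
\item[(a)] at least $|Z|/K$ positions of $Z$ are in $P$;
\item[(b)] after deleting at most $4|Z|/K$ of its symbols, the string $Z$ can be embedded in $P$.
\end{enumerate}

Given $q$, repeatedly cut from $Y$ the shortest prefix with at least $q$ copies of each symbol. Call these prefixes \emph{$q$-arches} (for $q=1$ this is the factorization of \cite{Heb91}), and let $N_q$ be their number. Greedy cutting maximizes the number of such disjoint substrings, so $N_q$ is nonincreasing in $q$. If $N_1\ge m$, let $P$ contain a $0$ and a $1$ from each of $m$ arches. Then (b) always holds.

Otherwise, let $q$ be the least power of two with $qN_q\ge Km$ or $q\ge m$, and put $N=N_q$. The $q$-arches and the leftover suffix split $Y$ into $N+1$ pieces. Let $P$ contain the first $q$ copies of each symbol in each piece, or all copies if there are fewer. By the minimality of $q$, we have $|P|\le 2q(N+1)=O(Km)$.

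In each piece some symbol occurs at most $q$ times, so all its occurrences there are in $P$. If (a) fails, deleting these occurrences removes fewer than $|Z|/K$ symbols from $Z$ and leaves a unary string $Z_i$ in each piece. If $q\ge m$, each $Z_i$ embeds in $P$ within its own piece. If $q<m$, then $N\ge Km/q>K$. In this case we delete the $\lceil N/K\rceil+1$ shortest strings $Z_i$, losing at most $3|Z|/K$ more symbols. Each remaining $Z_i$ embeds in the part of $P$ lying in any $\lceil|Z_i|/q\rceil$ arches. Together they need at most $m/q+N-\lceil N/K\rceil\le N$ arches, so (b) holds.

We now define sets $P_j(Y,m)$ recursively, starting with $P_0=\emptyset$. Split $Y$ into $|P|$ substrings, each containing one position of $P$, and build a balanced binary tree with these leaves. Each node is a substring $I$ with some number $w(I)$ of leaves, and its parent has at most $3w(I)$ leaves. Let $P_j(Y,m)$ be the union of
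\begin{itemize}
\item the set $P$,
\item the first $2K$ symbols of each of the first $4K$ runs of every leaf, and
\item the sets $P_{j-1}(I,6Kw(I))$ for all nodes $I$.
\end{itemize}
The second item preserves every subsequence of length at most $2K$ of every leaf.

We claim that $Z$ embeds in $P_j(Y,m)$ after deleting at most a $\max\{4/K,(1-\frac1{2K})^j\}$ fraction of its symbols. This is clear if $j=0$ or (b) holds, so assume (a). Call $I$ \emph{heavy} if it contains at least $2Kw(I)$ positions of $Z$. By (a) the root is not heavy. Hence each maximal heavy node $I$ contains fewer than $6Kw(I)$ positions of $Z$, and the claim for $j-1$ applies to it.

The maximal heavy nodes contain at most $|Z|/(2K)$ positions of $P$ in total. By (a), at least $|Z|/(2K)$ positions of $Z$ therefore lie outside them. These lie in leaves that are not heavy, where nothing has to be deleted. This proves the claim.

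Take $j=O(K\log K)$, so that the deleted fraction is at most $\eps$. Each of these constantly many levels of recursion multiplies the size and the running time by $O(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Let $L=\lcs(A,B)$, and assume $L\ge1$ and $\eps\le1/4$. Let $m$ be the sum of the lengths of the longest all-zero and all-one common subsequences, so that $L\le m\le2L$. Apply Lemma~\ref{lem:kernel} to both strings. This gives $A'$ and $B'$ of length $O(m\log^an)$ with
\[\lcs(A',B')\ge(1-\eps)^2L\ge m/4.\]
So Theorem~\ref{thm:long} applies to $A'$ and $B'$ with $1/\lambda=O(\log^an)$. We run it $O(\log n)$ times, keep the longest output, and rescale $\eps$ and $\delta$.

For larger alphabets we use the reduction of \cite{AV21}. Some two symbols make up at least a $2/k$ fraction of the LCS, so it suffices to run the binary algorithm on the restrictions of $A$ and $B$ to each pair of symbols.
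\end{proof}

\section{Approximating Long Subsequences}
\label{sec:long}

This section proves Theorem~\ref{thm:long}. We pad both strings to length $n$ with two fresh symbols. We assume $\eps\le1/4$ and $\delta\le1$. We also assume $\lambda\ge n^{-1/2}$, since otherwise the quadratic algorithm suffices.

The algorithm estimates, for a pair of substrings and a height $h$, what fraction of $2^h$ matches the pair can supply. Estimates improve from round to round, and each round costs $16$ times more than the previous one. We can afford to compute estimates at height $h+d$ exhaustively from those at height $h$ if we use values that are $d$ rounds old. However, these delays add up to about $\log n$ rounds. Our goal is to bring the total delay down to a small fraction of $\log n$, plus $O(\log(1/\lambda))$.

Let $r_0$ be a sufficiently large integer in terms of $\eps$ and $\delta$, and let $n$ be sufficiently large in terms of $r_0$. Define $r_{i+1}=r_i\lfloor\sqrt{r_i}\rfloor$. Let $R_*$ be the largest $r_i$ not exceeding $\sqrt{\log n}$, so $R_*\ge(\log n)^{1/3}$. For large absolute constants $C_0$ and $C_1$, set
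\[
T_*=\Big\lceil\frac{C_1}{\eps}\Big(\frac{\log n}{\sqrt{r_0}}+r_0^{36}4^{r_0}\log\frac1\lambda\Big)\Big\rceil,
\qquad \Lambda=\frac{\log^3n}{\lambda},
\qquad U_0=\big(2^{R_*+T_*}\Lambda\big)^{C_0}.
\]
Here $T_*\le(\log n)^{3/2}$ is the total number of rounds.

The algorithm draws a uniformly random integer $h_0\in[R_*,2R_*)$. Let $H$ be the largest integer with $H\equiv h_0\pmod{R_*}$ and $2^H\le\eps\lambda n$. A \emph{height} is an integer $h\in[h_0,H]$ with $h\equiv h_0\pmod{r_0}$. Its \emph{rank} is the largest $r_i\le R_*$ dividing $h-h_0$.

\begin{definition}[Rectangles]
A \emph{rectangle} is a nonempty set $Q=(a,a']\times(b,b']\sub(0,n]^2$ with integer endpoints. It specifies a substring of $A$ and one of $B$, whose LCS has length $\lcs(Q)$. We write $|Q|$ for its area. A \emph{chain} is a sequence of rectangles, each preceding the next in both coordinates.

Let $u$ be the largest power of two dividing $a$ and $a'$, and let $u'$ be the largest dividing $b$ and $b'$. Put $\mu(Q)=uu'$, and define
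\[\kappa(Q)=\Big\lceil\log\frac{|Q|}{\mu(Q)}\Big\rceil,\qquad \ell(e,Q)=\log\frac{|Q|}{\mu(e)}\quad\text{for rectangles }e\sub Q.\]
We call $Q$ \emph{admissible} at height $h$ if its side lengths lie in $[2^{h-1},\Lambda2^h]$ and $\kappa(Q)\le T_*$.
\end{definition}

Thus $\kappa(Q)$ counts the bits of precision in the endpoints of $Q$, relative to its size.

\begin{lemma}[Counting Rectangles]\label{lem:count}
For every rectangle $Q$,
\[\sum_{e\sub Q}16^{-\kappa(e)}|e|^{1+\delta}\le r_0|Q|^{1+\delta}\qquad\text{and}\qquad\sum_{e\sub Q}8^{-\ell(e,Q)}\le4.\]
\end{lemma}

\begin{proof}
Fix the powers of two $u,u'$ belonging to $e$, and write its side lengths as $su$ and $s'u'$. There are at most $|Q|/(uu')$ choices of $(s,s')$, and at most $|Q|/(uu')$ rectangles for each choice.

In the first sum each rectangle contributes at most $(ss')^{-2}(uu')^{1+\delta}$, so the pair $(u,u')$ contributes $O(|Q|(uu')^\delta)$. In the second sum the pair contributes at most $uu'/|Q|$. Now sum the geometric series over $u$ and $u'$, using that $r_0$ is large in terms of $\delta$.
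\end{proof}

\begin{definition}[Tables and Estimators]
A \emph{table} $x$ at height $h$ with $T\le T_*$ rounds assigns to every rectangle $e$ a nondecreasing sequence $x(e)=(x_1(e),\dots,x_T(e))$ in $[0,1]$. This sequence is zero unless $e$ is admissible at height $h$. All sequences are taken to be zero in rounds $t\le0$. The table has \emph{price} $U$ if, for admissible $e$, we can compute $x_1(e),\dots,x_t(e)$ in time
\[U\cdot16^{t-\kappa(e)}|e|^{1+\delta}2^{-h}.\]

For $Q$ admissible at height $h+d$, define
\[z_t(Q)=2^{-d}\max\Big\{\sum_{e\in\mathcal C}x_t(e):\mathcal C\text{ is a chain of at most $2^d$ rectangles inside }Q\Big\}.\]
An \emph{estimator of depth $d$} takes $x$, $Q$ and a random seed, and outputs a nondecreasing sequence $y_1,\dots,y_T$ in $[0,1]$. The value $y_t$ must be determined by $Q$, the seed and $x_1,\dots,x_t$. The estimator \emph{errs} if $y_t>z_t(Q)$ for some $t$. It has \emph{overhead} $\Gamma\ge1$ if, for every seed and every table of price $U\ge U_0$, it computes $y_1,\dots,y_t$ in time
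\[\Gamma U\cdot16^t|Q|^{1+\delta}2^{-(h+d)}.\]
\end{definition}

Tables are evaluated only on demand. Each random choice in a seed is made when first needed and then stored, so repeated evaluations agree. Outputs are rounded down to multiples of $1/n$; the slack in the bounds below absorbs this.

When $d\le R_*$, the number of admissible $e\sub Q$ and the values $2^{\ell(e,Q)}$ are polynomial in $2^{R_*+T_*}\Lambda$. This is because the endpoints of $e$ are multiples of $\max(1,2^{h-1-T_*})$. We call a computation \emph{local} if, apart from reading tables, it takes time polynomial in $2^{R_*+T_*}\Lambda$. By the choice of $U_0$, the local computations of an estimator add at most $1$ to its overhead.

We next describe the rectangles against which estimators are compared. These are used only in the analysis. Fix an LCS of length $L\ge\lambda n$, at positions $a_1<\dots<a_L$ of $A$ and $b_1<\dots<b_L$ of $B$. Set $a_0=b_0=0$, reset $a_L=b_L=n$, and extend the sequences by $a_{s+L}=a_s+n$ and $b_{s+L}=b_s+n$. The $s$th match lies in $(a_{s-1},a_s]\times(b_{s-1},b_s]$.

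\begin{definition}[Nodes]
Draw a uniformly random integer $\theta\in[0,2^H)$. The \emph{roots} are the intervals $(s,s+2^H]\sub(0,L]$ with $s\equiv\theta\pmod{2^H}$. Cutting the roots into intervals of length $2^h$ gives the \emph{nodes} at height $h$. For a node $v=(s,s+2^h]$, let
\[\bx(v)=(a_s,a_{s+2^h}]\times(b_s,b_{s+2^h}].\]

If $h$ has rank $R$, put $p(h)=\lceil60\log R\rceil$. The \emph{margins} of $v$ are its first and last $2^{h-p(h)}$ indices. They span two closed intervals in each coordinate. Take the largest power of two not exceeding the length of either interval, and choose a multiple of it in each. These endpoints define a rectangle $Q_v\sub\bx(v)$ containing all matches of $v$ outside the margins.

The \emph{toll} $\tau_v$ is $\lceil\ell(Q_v,\bx(v))\rceil$, plus $T_*$ if $\bx(v)$ has a side longer than $\Lambda2^h$.

A node at height $h>h_0$ has $2^{r_0}$ descendants at height $h-r_0$, whose boxes cut each side of $\bx(v)$ into $2^{r_0}$ parts. We call $v$ \emph{crooked} if some cut is more than $2^{-r_0}$ times the side length away from where it would be if the parts were equal.
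\end{definition}

Note that $\tau_v\ge\kappa(Q_v)$, and that $\tau_v\ge T_*$ whenever $Q_v$ is not admissible. Also, suppose the height of $v$ has rank at least $R=r_i$, and let $u$ be a random descendant of $v$ at a given height at least $R$ lower. Then
\begin{equation}\label{eq:margin}
\Pr[\bx(u)\not\sub Q_v]\le2(R^{-60}+2^{-R})\le4R^{-60}.
\end{equation}

The second bound of the next lemma is an entropy version of the deviation bound of \cite{MR26}.

\begin{lemma}[Typical Nodes]\label{lem:geometry}
Let $\avg_h$ denote the average over the nodes $v$ at height $h$. With expectations over $h_0$ and $\theta$, and with absolute implied constants,
\[\E\sum_h\avg\nolimits_h\tau_v=O\Big(\frac{\log r_0}{r_0}\log n\Big),\qquad
\E\sum_{h>h_0}\avg\nolimits_h\mathbf 1[v\text{ crooked}]=O\Big(4^{r_0}\log\frac1\lambda\Big).\]
\end{lemma}

\begin{proof}
The roots cover at least $(1-2\eps)L\ge L/2$ indices, and a given $s$ starts a node at height $h$ with probability at most $2^{-h}$ over $\theta$. So for a nonnegative function of the starting point, the expectation of $\avg_h$ is at most twice its \emph{cyclic mean}, taken over all $0\le s<L$. Let $\phi(j)$ be the cyclic mean of
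\[\log\frac{(a_{s+2^j}-a_s)(b_{s+2^j}-b_s)}{4^j}.\]
Clearly $\phi\ge0$. By concavity of the logarithm, $\phi$ is nondecreasing and at most $2\log(n/L)\le2\log(1/\lambda)$.

The first part of $\tau_v$ is at most $3$ plus the sum, over both coordinates and both margins, of the logarithm of the side length divided by the length spanned by the margin. This bound has cyclic mean
\[3+4p(h)+2\big(\phi(h)-\phi(h-p(h))\big).\]
There are $O(\log n/r_i)$ heights of rank $r_i$, so the terms $3+4p(h)$ have the required sum. An increment $\phi(j)-\phi(j-1)$ is counted at height $h$ only if $j\le h<j+p(h)$. Since $h_0$ is uniform modulo each $r_i\le R_*$, the expected number of such heights is at most $\sum_i\lceil60\log r_i\rceil/r_i=O(\log r_0/r_0)$. The increments sum to at most $\log n$, so these terms also have the required sum. By Markov's inequality, the second part of $\tau_v$ has cyclic mean at most $2T_*/(\lambda\Lambda)$, which sums to $o(1)$ over all heights.

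For the second bound, suppose a side of length $W$ is cut into parts $W_1,\dots,W_M$, where $M=2^{r_0}$. Then $\log(W/M)-\avg_c\log W_c$ is the relative entropy of the uniform distribution with respect to $(W_c/W)_c$. It is nonnegative, and by Pinsker's inequality it is at least $M^{-2}$ if this side makes $v$ crooked. Its sum over the two sides has cyclic mean $\phi(h)-\phi(h-r_0)$, which telescopes.
\end{proof}

\begin{definition}[Loss]
Write $S(y)=\sum_{t=1}^Ty_t$. An estimator \emph{for $T'$ rounds} is one that we run only on tables with at most $T'$ rounds. If its depth is $d$, it has \emph{loss} $\Delta(\cdot)\ge0$ when the following holds. For every such table $x$ at height $h$ and every node $v$ at height $h+d$ with $Q_v$ admissible, its output on $Q_v$ satisfies
\[\E\,S(y)\ge\avg_uS(x(Q_u))-\Delta(v).\]
Here $u$ ranges over the descendants of $v$ at height $h$, and the expectation is over the seed.

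Estimators of depth $r_i$ are run only at heights $h\equiv h_0\pmod{r_i}$. Such an estimator is \emph{good} if it is for $r_i^{36}$ rounds and errs with probability at most $2^{-r_i}$ on every input.
\end{definition}

Delaying a sequence by one round decreases $S$ by at most $1$, so loss plays the role of delay. Our estimators read current values through the following routine.

\begin{lemma}[Sampling]\label{lem:sample}
Let $\xi>0$ be sufficiently small, let $N\ge1$, and consider finitely many items with known costs $c_e$. We can draw a set of items of total cost at most $\xi^{-6}N^{-1}\sum_ec_e$ with the following property. For any fixed numbers $q_e,w_e\in[0,1]$ with $\sum_eq_e\le N$, the drawn items yield an estimate $\hat w\in[0,1]$ of $\bar w=N^{-1}\sum_eq_ew_e$ such that
\[\Pr[\hat w>\bar w]\le\exp(-1/(3\xi))\qquad\text{and}\qquad\E\,\hat w\ge\bar w-3\xi.\]
\end{lemma}

\begin{proof}
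Draw each item independently with probability $\rho=\min(1,\xi^{-3}/N)$. The sum of $q_ew_e/(\rho N)$ over the drawn items has mean $\bar w\le1$. Either it is exact or its terms lie in $[0,\xi^3]$. By the Chernoff bound, it deviates by more than $\xi$ in a given direction with probability at most $\exp(-1/(3\xi))$. Let $\hat w$ be this sum minus $\xi$, clipped to $[0,1]$. If the drawn set exceeds the cost bound, discard it and put $\hat w=0$ instead. This has probability at most $\xi^3$ by Markov's inequality. Both claims follow.
\end{proof}

We start with an estimator of constant depth, which only tries straight lines.

\begin{lemma}[Straight Lines]\label{lem:base}
There is a good estimator of depth $r_0$ with overhead $r_0^{O(1)}$ and loss $1+r_0^{36}\cdot\mathbf 1[v\text{ crooked}]$.
\end{lemma}

\begin{proof}
Let $M=2^{r_0}$, $G=2^{\lceil40\log r_0\rceil}$, $N=M/G$ and $\xi=r_0^{-40}$. Dilate $Q$ by a factor of $3$ about its center, and divide the result into a $3M\times3M$ grid of equal cells, allowing real coordinates. A \emph{tile} is a rectangular union of cells, at most $4G$ cells long in each direction. Its value in round $t$ is $1/G$ times the largest sum of $x_t$ over a chain of at most $G$ rectangles lying in both the tile and $Q$.

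Given two grid points in increasing order, divide the segment between them into $N$ equal parts and round the division points down to the grid. Consecutive points span $N$ tiles, possibly empty, which we call a \emph{line}. The average value of the tiles of a line is at most $z_t(Q)$.

Apply Lemma~\ref{lem:sample} once, with the tiles as items. The cost of a tile is the sum of $16^{-\kappa(e)}|e|^{1+\delta}$ over the admissible $e\sub Q$ that it contains. Let $y_t$ be the largest estimate of the average value of any line in any round up to $t$. Each $e$ lies in at most $(4G)^4$ tiles, so Lemma~\ref{lem:count} gives overhead $O(\xi^{-6}G^5r_0)$. The probability of erring is at most $r_0^{36}(3M+1)^4\exp(-1/(3\xi))\le2^{-r_0}$.

The loss bound is trivial for crooked $v$, so suppose $v$ is not crooked and $Q=Q_v$. Consider a side of $\bx(v)$, of length $W$. By \eqref{eq:margin}, the corresponding side of $Q$ has length between $W/2$ and $W$. So the grid covers $\bx(v)$, and its cells have length at most $W/M$ in this direction.

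Take the line between the corners of $\bx(v)$, rounded down to the grid. Its points are within $2W/M$ of the points that divide the side evenly. As $v$ is not crooked, its $j$th tile contains the boxes of all but at most $6$ of the $j$th group of $G$ descendants of $v$. By \eqref{eq:margin}, the line has average value at least $\avg_ux_t(Q_u)-6/G-4r_0^{-60}$. Hence $\E\,y_t\ge\avg_ux_t(Q_u)-O(r_0^{-40})$, and we sum over at most $r_0^{36}$ rounds.
\end{proof}

This estimator loses a constant in every round, so it cannot be run for $T_*$ rounds directly. The next lemma extends the number of rounds at almost no extra loss. To state it, let $R=r_i\le R_*$ and $r=r_{i+1}$, so that $r\le R^{3/2}$. Put $K=rR$ and $\sigma=r^{-21}$. For a nondecreasing sequence $y$ in $[0,1]$, define
\[F_t(y)=\min(y_t,\,y_{t-K}+\sigma),\qquad\Psi(y)=\Big(1-\frac1r\Big)S(y)+\frac1r\sum_{t=1}^TF_t(y).\]
Thus $\Psi$ is $S$ with a small penalty for rising quickly. Delaying $y$ by one round decreases $\Psi$ by at most $1$. Since $\sum_t(y_t-y_{t-K})\le K$, we also have
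\begin{equation}\label{eq:psi}
S(y)-R\le\Psi(y)\le S(y).
\end{equation}

\begin{lemma}[More Rounds]\label{lem:rounds}
Suppose there is a good estimator of depth $R$ with overhead $\Gamma$ and loss $\Delta$. Then there is an estimator of depth $R$ for $r^{36}$ rounds with overhead $r^{O(1)}\Gamma$ that errs with probability at most $2^{-r^{39}}$. Its output on an admissible $Q_v$ satisfies
\[\E\,\Psi(y)\ge\avg_u\Psi(x(Q_u))-\Delta(v)-3-\frac1{r^2}\avg_u\ell(Q_u,\bx(v)),\]
where $u$ ranges over the descendants of $v$ at the height of $x$.
\end{lemma}

We prove this in Section~\ref{sec:rounds}. Its error probability is small enough for us to stack many copies of the estimator, and the cost \eqref{eq:psi} of passing from $S$ to $\Psi$ is paid only once per stack.

\begin{lemma}[More Depth]\label{lem:depth}
Under the hypothesis of Lemma~\ref{lem:rounds}, let $J\ge1$ satisfy $JR\le r^2$. Then there is an estimator of depth $JR$ for $r^{36}$ rounds, usable at heights $h\equiv h_0\pmod R$, with overhead $(r^{O(1)}\Gamma)^J$ and error probability at most $2^{-r^3}$. If $V_j$ is the set of descendants of $v$ at height $h+jR$, its loss at $v$ is at most
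\begin{equation}\label{eq:loss}
\sum_{j=1}^J\avg_{w\in V_j}\Delta(w)+\sum_{j=1}^{J-1}\avg_{w\in V_j}\tau_w+(R+4J)+\frac2{r^2}\sum_{j=0}^{J-1}\avg_{w\in V_j}\ell(Q_w,\bx(v)).
\end{equation}
\end{lemma}

\begin{proof}
Given $x$ and $Q$, we define tables $x^j$ at heights $h+jR$, starting with $x^0=x$. Let $1\le j<J$, and let $e\sub Q$ be admissible at height $h+jR$ with $\ell(e,Q)\le r^{38}$. Then $x^j(e)$ is the output of Lemma~\ref{lem:rounds} on $x^{j-1}$ and $e$, delayed by $\kappa(e)$ rounds. For all other $e$ it is zero. We return the output of Lemma~\ref{lem:rounds} on $x^{J-1}$ and $Q$. All these applications use independent seeds.

The delay supplies the factor $16^{-\kappa(e)}$ in the definition of price. So each level multiplies the price by $r^{O(1)}\Gamma$, which gives the overhead.

By Lemma~\ref{lem:count} there are at most $4J\cdot8^{r^{38}}$ applications. Except with probability $2^{-r^3}$, none of them errs. In that case, substituting chains into chains shows that the whole estimator does not err.

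Now let $Q=Q_v$, and let $w\in V_j$ with $1\le j<J$. Write $T$ for the number of rounds. If Lemma~\ref{lem:rounds} is applied to $Q_w$, we use its guarantee conditioned on $x^{j-1}$, and the delay costs at most $\tau_w$ more. Otherwise $x^j(Q_w)=0$, and we lose at most $T\le\min(T_*,r^{36})$ at $w$. This happens for one of three reasons.
\begin{itemize}
\item $Q_w$ is not admissible. Then $T\le\tau_w$.
\item $Q_w\not\sub Q$. By \eqref{eq:margin} this affects at most a $4r^{-40}$ fraction of $V_j$, and so costs at most $1$ on average.
\item $\ell(Q_w,Q)>r^{38}$. Then $T\le\ell(Q_w,\bx(v))/r^2$.
\end{itemize}
Average over $V_j$, sum over $j$, and add the guarantee for the final application at $v$. Since $\ell(Q_u,\bx(w))\le\ell(Q_u,\bx(v))$, applying \eqref{eq:psi} gives \eqref{eq:loss}.
\end{proof}

We can now assemble the algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Start from Lemma~\ref{lem:base} and apply Lemma~\ref{lem:depth} repeatedly with $J=r_{i+1}/r_i$. This gives good estimators of depths $r_0,r_1,\dots,R_*$. Apply it once more with $R=R_*$ and $J=(H-h_0)/R_*$. In this last step $r>\sqrt{\log n}$, so $JR\le r^2$ and $T_*\le r^{36}$. We obtain an estimator of depth $H-h_0$ for $T_*$ rounds. Its overhead $\Gamma$ satisfies
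\[\log\Gamma\le\sum_i\frac{\log n}{r_i}\cdot O(\log r_i)=O\Big(\frac{\log r_0}{r_0}\log n\Big).\]

To bound its loss, we unroll \eqref{eq:loss} and average over the roots. There are four kinds of terms.
\begin{itemize}
\item Lemma~\ref{lem:base} contributes $\sum_{h>h_0}\avg_h(1+r_0^{36}\mathbf 1[v\text{ crooked}])$.
\item The tolls contribute at most $\sum_h\avg_h\tau_v$, since a height occurs in the second sum of \eqref{eq:loss} only when $R$ is its rank.
\item The terms $R+4J$ contribute $O(\log n/\sqrt{r_i})$ for each $R=r_i<R_*$, and at most $R_*+4\log n/R_*$ in the last step.
\item In the last sum we use $\ell(Q_w,\bx(v))\le\tau_w+\log(|\bx(v)|/|\bx(w)|)$. These tolls contribute at most $\sum_h\avg_h\tau_v$, because $\sum_i2/r_{i+1}^2\le1$. The logarithms contribute at most $2J/r^2\le2/R$ times the average drop in $\log|\bx(\cdot)|$ from $v$ to $V_0$. For each $R=r_i$ these drops telescope to at most $2\log n$, so the total is $O(\log n/r_0)$.
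\end{itemize}

We run the estimator on the table at height $h_0$ given by
\[x_t(e)=\min\big(1,\lcs(e)/2^{h_0}\big)\qquad\text{for admissible $e$ and }1\le t\le T_*.\]
The quadratic algorithm gives this table price $U_0$. For a node $u$ at height $h_0$, the rectangle $Q_u$ contains all but a $2R_*^{-60}$ fraction of the matches of $u$. Therefore $S(x(Q_u))\ge T_*-1-\tau_u$.

Let $y(Q)$ be the output on $Q$, taken to be zero if $Q$ is not admissible at height $H$. A root $v$ with $Q_v$ inadmissible loses at most $T_*\le\tau_v$. Combining these bounds with Lemma~\ref{lem:geometry} and the definition of $T_*$ gives
\[\E\avg_{\text{roots }v}S(y(Q_v))\ge T_*-O\Big(\frac{\log n}{\sqrt{r_0}}+r_0^{36}4^{r_0}\log\frac1\lambda\Big)\ge(1-\eps)T_*.\]
Outputs are nondecreasing and at most $1$. By Markov's inequality, the average of $y_{T_*}(Q_v)$ over the roots is at least $1-4\eps$ with probability at least $3/4$.

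The algorithm gives each admissible $Q$ at height $H$ the weight $2^Hy_{T_*}(Q)$ and finds a chain of maximum weight. The rectangles $Q_v$ of the roots form a chain. So with probability at least $3/4$, the weight found is at least $(1-4\eps)(1-2\eps)L\ge(1-6\eps)L$.

To extract a subsequence, we descend through the tables $x^j$ from the last use of Lemma~\ref{lem:depth}. A rectangle $e$ at height $h=h_0+jR_*<H$ has weight $2^hx^j_{T_*}(e)$. Replace each rectangle of the current chain by a heaviest chain inside it at the next level down. With probability at least $1-n^42^{-r^3}=1-o(1)$, none of the applications of Lemma~\ref{lem:rounds} defining these tables and the outputs errs, and then the total weight never decreases. At height $h_0$ we concatenate exact solutions for the rectangles of the chain. The result is always a common subsequence, and its length is at least the final weight.

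It remains to bound the time. At most $U_0$ rectangles are admissible at height $H$, since $n/2^H\le2^{R_*}/(\eps\lambda)$. Any chain of admissible rectangles at height $h$ has total area at most $\Lambda2^hn$, so it satisfies $\sum_e|e|^{1+\delta}2^{-h}\le\Lambda n^{1+2\delta}$. By Lemma~\ref{lem:count}, computing the first chain and performing each step of the descent therefore take time
\[\Gamma U_0^{O(1)}n^{1+2\delta}\le n^{1+2\delta+O(1/(\eps\sqrt{r_0}))+o(1)}\,\lambda^{-C},\qquad C=O(r_0^{36}4^{r_0}/\eps).\]
The implied constants in the exponents are absolute, so this is $O(n^{1+3\delta}\lambda^{-C})$ for large $r_0$. We repeat the whole algorithm $O(\log n)$ times, keep the longest output, and rescale $\eps$ and $\delta$.
\end{proof}

\section{Proof of Lemma~\ref{lem:rounds}}
\label{sec:rounds}

This section supplies the remaining lemma. We split the rounds into two kinds. There are few rounds in which $z_t(Q)$ rises quickly, so the given estimator can handle all of them. In the other rounds we predict a good chain from old values and evaluate it by sampling. The prediction may miss sudden jumps of individual entries of the table. The penalty in $\Psi$ pays for this, because such jumps are penalized in the input and do not appear as jumps in $z_t(Q)$.

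\begin{proof}[Proof of Lemma~\ref{lem:rounds}]
Fix a table $x$ with $T\le r^{36}$ rounds and a rectangle $Q$. Let $M=2^R$ and $\xi=r^{-40}$, and recall that $K=rR\le r^2$ and $\sigma=r^{-21}$. Let $\mathcal P$ be the convex hull of the indicator vectors of chains of at most $M$ admissible rectangles inside $Q$. Write
\[\ip{q}{w}=\frac1M\sum_eq_ew(e),\qquad\|q\|=\frac1M\sum_e|q_e|,\qquad z_t=z_t(Q)=\max_{q\in\mathcal P}\ip{q}{x_t}.\]
To compute the first $t$ outputs, we begin by reading $x_1(e),\dots,x_{t-R}(e)$ for every admissible $e\sub Q$. By Lemma~\ref{lem:count} this has overhead at most $r_02^R16^{-R}\le1$. A local dynamic program then gives $z_1,\dots,z_{t-R}$.

Let \emph{phase} $j$ consist of the rounds in $((j-1)K,jK]$. Call the phase and its rounds \emph{slow} if
\[(j+1)K\le T\qquad\text{and}\qquad z_{(j+1)K}-z_{(j-2)K}\le\sigma,\]
and \emph{fast} otherwise. At most $3/\sigma+2$ phases are fast. In a round of phase $j$, we know the types of all phases up to $j-3$.

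In every round we compute two estimates $f_t$ and $s_t$, described below, and output
\[y_t=\max_{t'\le t}\,\max(z_{t'-R},f_{t'},s_{t'}).\]

For the guarantee on $\Psi$ we take $Q=Q_v$. Let $q^*\in\mathcal P$ be the indicator of the chain of those $Q_u$ that are admissible and lie inside $Q$. Put $X_t=\ip{q^*}{x_t}\le z_t$ and $\bar\ell=\avg_u\ell(Q_u,\bx(v))$.

\paragraph*{Case 1: fast rounds.}
Let $t$ lie in phase $j$, and guess the types of phases $j-2$ and $j-1$. List the rounds of all earlier phases known or guessed to be fast, followed by the rounds of phase $j$ up to $t$. This list $t_1<\dots<t_k=t$ has length
\[k\le(3/\sigma+5)K\le r^{24}\le R^{36}.\]
So we may run the given estimator on the table $(x_{t_1},\dots,x_{t_k})$ and keep its last output. Take the maximum over the at most four guesses. We do this with $\xi^{-3}$ independent seeds, using the same seeds for all rounds and guesses. Let $f_t$ be the average of the results, minus $\xi$.

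The lists depend only on $x$ and $Q$. Hence a given seed errs on one of its at most $4T$ runs with probability at most $4T2^{-R}\le\xi/2$. By the Chernoff bound, except with probability $\exp(-\xi^{-2}/6)$, at most a $\xi$ fraction of the seeds ever err. In that case $f_t\le z_t$ for all $t$.

If $x$ has price $U$, the listed table has price $O(16^{t-k}U)$, because $t_i\le t-k+i$. Thus each run has overhead $O(\Gamma)$, and all runs together have overhead $r^{O(1)}\Gamma$.

When $t$ is fast, the correct guess produces a prefix of the list of all fast rounds. Outputs do not depend on later rounds, so the loss bound for that one list gives
\begin{equation}\label{eq:fast}
\E\sum_{t\text{ fast}}f_t\ge\sum_{t\text{ fast}}X_t-\Delta(v)-\xi T.
\end{equation}

\paragraph*{Case 2: slow rounds.}
We use the optimistic regularized leader method of \cite{RS13}, and include its analysis. Let $\pi_e=8^{-\ell(e,Q)}/4$, so that $\sum_e\pi_e\le1$ by Lemma~\ref{lem:count}. Define
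\[\Phi(q)=\frac1M\sum_eq_e\ln\Big(1+\frac{q_e}{\pi_e}\Big)\ge0.\]
At any $q\in\mathcal P$, the second derivative of $\Phi$ in a direction $d$ is at least
\[\frac1M\sum_e\frac{d_e^2}{q_e+\pi_e}\ge\frac{(\sum_e|d_e|)^2}{M(M+1)}\ge\frac{\|d\|^2}2,\]
by the Cauchy--Schwarz inequality. Hence for $q,q'\in\mathcal P$,
\begin{equation}\label{eq:convex}
\Phi\Big(\frac{q+q'}2\Big)\le\frac{\Phi(q)+\Phi(q')}2-\frac{\|q-q'\|^2}{16}.
\end{equation}

Let $\eta=r^5$ and $g_t(e)=\min(x_t(e),x_{t-R}(e)+\sigma)$. Define
\[G_t(q)=\sum_{t'}\ip{q}{g_{t'}}-\frac{\Phi(q)}\eta,\qquad D_t(q)=G_t(q)+\ip{q}{x_{t-R}},\]
where $t'$ ranges over the slow rounds before $t$ with $t'\equiv t\pmod{3K}$. These rounds are at least three phases old, so $D_t$ is known in round $t$.

We deterministically compute $q_t\in\mathcal P$ maximizing $D_t$ to within $\xi$. The Frank--Wolfe method \cite{Jag13} does this with a number of linear optimizations over $\mathcal P$ that is polynomial in $1/\xi$, the diameter of $\mathcal P$ and a bound on the Hessian. The Hessian of $\Phi$ is diagonal with entries at most $2/\pi_e$, and each linear optimization is a dynamic program over chains. So this computation is local.

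Apply Lemma~\ref{lem:sample} once, with $N=M$, to the admissible $e\sub Q$ with costs $16^{-\kappa(e)}|e|^{1+\delta}$. Let $s_t$ be the resulting estimate of $\ip{q_t}{x_t}$. By Lemma~\ref{lem:count} the overhead is at most $r_0\xi^{-6}$. The points $q_t$ do not depend on the sample. Thus $s_t\le z_t$ for all $t$ except with probability $T\exp(-1/(3\xi))$, and $\E\,s_t\ge\ip{q_t}{g_t}-3\xi$. Together with Case 1, this proves the claimed overhead and error probability.

Next we compare $q_t$ with $q^*$. For any $q\in\mathcal P$ we have $D_t((q+q_t)/2)\le D_t(q_t)+\xi$, so \eqref{eq:convex} gives
\[D_t(q)\le D_t(q_t)+2\xi-\frac{\|q-q_t\|^2}{8\eta}.\]
The entries of $g_t-x_{t-R}$ lie in $[0,\sigma]$, so
\[\ip{q-q_t}{g_t-x_{t-R}}\le\sigma\|q-q_t\|\le\frac{\|q-q_t\|^2}{8\eta}+2\eta\sigma^2.\]
Adding these inequalities yields
\[\max_q\big(G_t(q)+\ip{q}{g_t}\big)\le\max_qG_t(q)+\ip{q_t}{g_t}+2\xi+2\eta\sigma^2.\]
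This telescopes over the slow rounds in each residue class modulo $3K$, starting from $\max_q(-\Phi(q)/\eta)\le0$. Evaluating the final maximum at $q^*$ and summing over the classes, we get
\[\sum_{t\text{ slow}}\ip{q_t}{g_t}\ge\sum_{t\text{ slow}}\ip{q^*}{g_t}-\frac{3K\Phi(q^*)}\eta-T(2\xi+2\eta\sigma^2).\]
Here $\Phi(q^*)\le3(1+\bar\ell)$, $K/\eta\le r^{-3}$ and $T\eta\sigma^2\le1/r$. Define
\[\gamma_t=X_t-\ip{q^*}{g_t}=\ip{q^*}{(x_t-x_{t-R}-\sigma)^+}.\]
Since $y_t\ge\max(f_t,s_t)$, the bound for slow rounds and \eqref{eq:fast} give
\begin{equation}\label{eq:raw}
\E\,S(y)\ge\sum_tX_t-\sum_{t\text{ slow}}\gamma_t-\Delta(v)-1-\frac{\bar\ell}{r^2}.
\end{equation}

\paragraph*{Combining the cases.}
It remains to pay for the terms $\gamma_t$. Let
\[\beta_t=\ip{q^*}{(x_t-x_{t-K}-\sigma)^+},\]
and call a round $t\le T$ \emph{calm} if $z_t-z_{t-K}\le\sigma$. The function $a\mapsto(a-\sigma)^+$ is superadditive on nonnegative numbers and $K=rR$, so $\sum_{i=0}^{r-1}\gamma_{t-iR}\le\beta_t$. If $t$ is slow, then $t,t+R,\dots,t+(r-1)R$ are all calm. Therefore
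\begin{equation}\label{eq:burst}
r\sum_{t\text{ slow}}\gamma_t\le\sum_{t\text{ calm}}\beta_t.
\end{equation}

In every round, $F_t(z)\ge F_t(X)\ge\ip{q^*}{\min(x_t,x_{t-K}+\sigma)}=X_t-\beta_t$. In a calm round we have the stronger bound $F_t(z)=z_t\ge X_t$. Also $y_t\ge z_{t-R}$ for all $t$, so $F_t(y)\ge F_{t-R}(z)$. Summing over $t$ gives
\begin{equation}\label{eq:smooth}
\sum_tF_t(y)\ge\sum_t(X_t-\beta_t)+\sum_{t\text{ calm}}\beta_t-R.
\end{equation}

Add $1-1/r$ times \eqref{eq:raw} to $1/r$ times \eqref{eq:smooth}. By \eqref{eq:burst}, the gain from the calm rounds covers the terms $\gamma_t$. We are left with
\[\E\,\Psi(y)\ge\sum_t\Big(X_t-\frac{\beta_t}r\Big)-\Delta(v)-2-\frac{\bar\ell}{r^2}.\]
The sum on the right equals $\frac1M\sum_eq^*_e\Psi(x(e))$. The table is zero on inadmissible rectangles, and by \eqref{eq:margin} at most a $4r^{-40}$ fraction of the $Q_u$ fail to lie inside $Q$. So the sum is at least $\avg_u\Psi(x(Q_u))-4r^{-40}T\ge\avg_u\Psi(x(Q_u))-1$, which proves the lemma.
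\end{proof}

\section{Open Problems}

Theorem~\ref{thm:main} shows that every constant ratio below $1$ is achievable in truly subquadratic time. The natural next goal is a $1-\eps$ approximation in $O(n^{1+\delta})$ time on all inputs. We obtain this for binary strings, and over any alphabet when the LCS has length $n^{1-o(1)}$. We do not obtain it in general, even for three symbols, and our proof of Theorem~\ref{thm:main} gives only $c=2^{-O(1/\eps^2)}$. The main obstacle is that when the LCS is polynomially shorter than the inputs, most nodes may be crooked. Extending Lemma~\ref{lem:kernel} to more symbols, if this is possible, would settle the case of fixed alphabets.

Our algorithms are also randomized, whereas the algorithm of \cite{HL23} is stated as deterministic. A deterministic version of Theorem~\ref{thm:main} would imply new circuit lower bounds \cite{AR18,CGLRR19}. It would be interesting to know how far above $1/2$ a deterministic truly subquadratic algorithm can get for binary strings.

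\end{document}
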